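# Counting perfect codes and bent functions with the reverse Minkowski theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B(n)$ be the number of $1$-perfect binary codes of length $n$. We prove that $\log B(n)=O\big(n\,2^{\,n-\sqrt{\pi n/2}}\big)$. The previous bound, due to Avgustinovich (1995), was $O(2^n n^{-3/2}\log n)$. Similar bounds hold for perfect codes and perfect colorings over every fixed alphabet. The same method shows that the logarithm of the number of bent functions in $n$ variables is $O\big(n^2\,2^{\,n-\sqrt{n/(2\pi)}}\big)$. The previous bound was $(11/32+o(1))2^n$, and the order $2^n$ had been conjectured to be correct. We treat these objects as short vectors in a coset of a lattice, compute the determinant of the lattice exactly, and use symmetry to exclude dense sublattices. The reverse Minkowski theorem of Regev and Stephens-Davidowitz then bounds the number of short vectors.

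## 1. Introduction

Throughout, $\log=\log_2$. The Hamming graph $H(n,q)$ has vertex set $V=\{0,\dots,q-1\}^n$, and two words are adjacent if they differ in exactly one position. We write $A$ for its adjacency operator and put $\|f\|^2=\sum_{x\in V}f(x)^2$. A set $C\subseteq V$ is a *$1$-perfect code* if every ball of radius $1$ contains exactly one word of $C$, that is, if $(A+I)\mathbf 1_C=\mathbf 1$.

### 1.1. Perfect codes

Let $B(n)$ be the number of $1$-perfect binary codes of length $n=2^m-1$. The problem of estimating $B(n)$ goes back to Vasil'ev's construction of nonlinear perfect codes [14]. To my knowledge, the best previous bounds give

$$
\frac{2^{(n+1)/2}}{n+1}\;\le\;\log B(n)\;\le\;O\!\left(\frac{2^n\log n}{n^{3/2}}\right). \tag{1}
$$

The lower bound in (1) is Vasil'ev's. Its lower-order terms were improved several times, most recently by Krotov and Avgustinovich [6], who conjectured that their construction gives almost all perfect codes.

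The upper bound is due to Avgustinovich [1]. It rests on the fact that a perfect code is determined by its words in a middle layer of the cube. Tokareva [12] extended it to uniformly packed codes. Linear reconstruction of this kind saves only a power of $n$, because the real solutions of $(A+I)f=\mathbf 1$ form an affine space of dimension $\Theta(2^n/\sqrt n)$.

We save more than any power of $n$.

**Theorem 1.** *For $n=2^m-1\ge3$,*
$$
\log B(n)\le 436\,(n+6)\,2^{\,n-\sqrt{\pi n/2}} .
$$

This is a special case of a bound that is uniform over all alphabets, eigenvalues and right-hand sides. Put
$$
\tau(N)=100\pi(\ln N+2)^2 .
$$

**Theorem 2.** *Let $n\ge1$, $q\ge2$, $\lambda\in\mathbb R$, $R\ge0$ and $g:V\to\mathbb R$. The number of functions $f:V\to\mathbb Z$ with $Af-\lambda f=g$ and $\|f\|^2\le R$ is at most*
$$
\tfrac32\exp\!\Big(\tau(q^n)\,R\;q^{\,4-\sqrt{\pi n/q}}\Big).
$$
*For $q=2$, the constant $4$ can be replaced by $1$.*

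A *perfect $k$-coloring*, or equitable partition, is a partition of $V$ into $k$ cells whose indicator functions span an $A$-invariant space. The distance partition of a completely regular code is an example. An *$n$-ary quasigroup of order $q$*, or Latin hypercube, is a map $\{0,\dots,q-1\}^n\to\{0,\dots,q-1\}$ that is bijective in each argument when the others are fixed.

**Corollary 3.** *Fix $q\ge2$ and $k\ge 2$, and let $n\to\infty$.*

*(a) The logarithm of the number of $1$-perfect codes in $H(n,q)$ is $O\big(n\,q^{\,n-\sqrt{\pi n/q}}\big)$.*

*(b) The logarithm of the number of all perfect $k$-colorings of $H(n,q)$ is $O\big(n^{2k}q^{\,n-\sqrt{\pi n/q}}\big)$.*

*(c) The logarithm of the number of $n$-ary quasigroups of order $q$ is $O(n^2\gamma_q^{\,n})$, where $\gamma_q=q^{(q-2)/(q-1)}$.*

In (c), Potapov and Krotov [8] proved the bound $O((q-2)^n)$ for $q\ge5$. We have $\gamma_q<q-2$ for every $q\ge8$, and $\gamma_q=q-\ln q+o(1)$ as $q\to\infty$.

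### 1.2. Bent functions

The Walsh transform of $b:\mathbb F_2^n\to\mathbb F_2$ is $W_b(u)=\sum_x(-1)^{b(x)+u\cdot x}$. The function $b$ is *bent* if $|W_b(u)|=2^{n/2}$ for all $u$. It is *plateaued* if $W_b$ takes values in $\{0,\pm2^{r}\}$ for some integer $r\ge n/2$.

Let $\mathcal B_n$ be the set of bent functions in an even number $n$ of variables. The known lower bounds on $\log|\mathcal B_n|$ have order $n2^{n/2}$; see [9]. The best previous upper bound is Potapov's [7]:
$$
\log|\mathcal B_n|\le \left(\tfrac{11}{32}+o(1)\right)2^n.
$$

Tokareva [13] conjectured that $\log|\mathcal B_n|$ has order $2^n$. This would follow from her conjecture that every function of degree at most $n/2$ is a sum of two bent functions. The latter conjecture was recently refuted by explicit examples [3], but those examples do not decide the order of $\log|\mathcal B_n|$.

**Theorem 4.** *For every $n\ge1$, the logarithm of the number of Boolean functions in $n$ variables whose Walsh coefficients are all divisible by $2^{\lceil n/2\rceil}$ is at most*
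$$
218\,(n+3)^2\;2^{\,n-\sqrt{(n-1)/(2\pi)}} .
$$
*This class contains all bent and all plateaued functions. In particular, $\log|\mathcal B_n|=o(2^n)$.*

There are at least $2^{2^{n-1}}$ functions of degree at most $n/2$. Theorem 4 therefore implies that, for every fixed $c$, almost none of them is a sum of at most $n^c$ bent functions.

### 1.3. Method and scope

The integer solutions of $(A+I)f=\mathbf 1$ form a coset of the lattice of integer-valued eigenfunctions with eigenvalue $-1$. The proof has three steps.

1. We find a basis of the lattice of integer-valued eigenfunctions for every eigenvalue of every Hamming graph, and compute its determinant (Theorem 7). In the case of perfect codes, the determinant per dimension is $2^{\Theta(\sqrt n)}$.
2. The automorphism group acts irreducibly on each eigenspace. This forces every sublattice to have at least the same determinant per dimension.
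3. By the reverse Minkowski theorem [10], a lattice with no dense sublattice has few short vectors.

We do not settle the Krotov–Avgustinovich conjecture, and it remains open whether $\log\log B(n)\le(1-\varepsilon)n$ for some $\varepsilon>0$. Section 7 shows that a saving of order $\sqrt n$ in the exponent is best possible in the generality of Theorem 2. The numerical constants have not been optimized.

## 2. Short vectors in symmetric lattices

A lattice need not have full rank in the ambient space. Its determinant is the square root of the Gram determinant of a basis, and $\det\{0\}=1$. For a lattice $L$ of rank $d\ge1$, put
$$
\delta(L)=(\det L)^{2/d}.
$$
The following theorem is the only deep result that we use.

**Reverse Minkowski theorem** (Regev and Stephens-Davidowitz [10, Theorem 1.2]). *Let $L$ be a lattice of rank $d\ge 1$ such that $\det M\ge1$ for all sublattices $M\subseteq L$, of all ranks. Then*
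$$
\sum_{y\in L}e^{-\tau(d)\|y\|^2}\le\tfrac32 .
$$

Its hypothesis can be verified by symmetry. The next lemma is a standard consequence of the stability theory of Stuhler [11] and Grayson [4]; see also Bost [2]. We include the proof.

**Lemma 5.** *Let $L\subseteq\mathbb Z^N$ be a nonzero lattice. Suppose that a group $G$ of orthogonal maps preserves $L$ and acts irreducibly on its real span. Then $\delta(M)\ge\delta(L)$ for every nonzero sublattice $M\subseteq L$.*

*Proof.* Call a sublattice $M$ *primitive* if $M=L\cap\operatorname{span}M$. Primitive sublattices $M,M'$ satisfy
$$
\det(M+M')\,\det(M\cap M')\le\det M\,\det M'. \tag{2}
$$
Indeed, $\det M'/\det(M\cap M')$ is the determinant of the projection of $M'$ orthogonally to $M\cap M'$. Likewise, $\det(M+M')/\det M$ is the determinant of the projection of $M'$ orthogonally to $M$. The second lattice is an orthogonal projection of the first and has the same rank, so its determinant is no larger.

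Squared determinants of sublattices of $L$ are positive integers, so $\delta$ attains a minimum on the nonzero sublattices. Rescale $L$ so that this minimum is $1$. Then all sublattices have determinant at least $1$, and those with determinant $1$ are primitive.

Let $M$ have the largest rank among the sublattices with determinant $1$. For $g\in G$, inequality (2) gives $\det(M+gM)=1$. By maximality, $gM\subseteq\operatorname{span}M$. Thus $\operatorname{span}M$ is a nonzero invariant subspace, and it equals $\operatorname{span}L$. Since $M$ is primitive, $M=L$. Hence $L$ attains the minimum. ∎

**Proposition 6.** *Under the hypotheses of Lemma 5, for all $v\in\mathbb R^N$ and $R\ge0$,*
$$
\#\{y\in L+v:\|y\|^2\le R\}\le\tfrac32\exp\!\big(\tau(N)R/\delta(L)\big).
$$

*Proof.* Put $c=\tau(N)/\delta(L)$. By Lemma 5, the reverse Minkowski theorem applies to $\delta(L)^{-1/2}L$. The rank of $L$ is at most $N$, so
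$$
\sum_{y\in L}e^{-c\|y\|^2}\le \tfrac32.
$$

The same bound holds for the sum over $L+v$. For $v\in\operatorname{span}L$, this follows from Poisson summation, because the Fourier transform of a Gaussian is positive. A component of $v$ orthogonal to $L$ only decreases the sum.

Each point being counted contributes at least $e^{-cR}$ to the sum over $L+v$, and the claim follows. ∎

## 3. The lattice of integer eigenfunctions

### 3.1. Eigenspaces

Let $e_a$ be the indicator function of the letter $a\in\{0,\dots,q-1\}$. The functions
$$
\varphi_0=1,\qquad \varphi_1=e_1,\qquad \varphi_a=e_a-e_1\quad(2\le a\le q-1)
$$
form a $\mathbb Z$-basis of the integer-valued functions on the alphabet. Put
$$
\psi_1=\varphi_1-1/q,\qquad \psi_a=\varphi_a\quad(a\ne1).
$$
Then $\psi_1,\dots,\psi_{q-1}$ form a basis of the real functions with sum zero.

For a word $s\in V$, let $|s|$ be its weight, that is, the number of its nonzero letters. Define
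$$
\Phi_s(x)=\prod_{i=1}^n\varphi_{s_i}(x_i),\qquad \Psi_s(x)=\prod_{i=1}^n\psi_{s_i}(x_i).
$$
The $\Phi_s$ form a $\mathbb Z$-basis of $\mathbb Z^V$. The $\Psi_s$ form a basis of $\mathbb R^V$ consisting of eigenfunctions of $A$. The eigenspaces and their eigenvalues are
$$
U_w=\operatorname{span}\{\Psi_s:|s|=w\},\qquad \lambda_w=n(q-1)-qw\qquad(0\le w\le n).
$$
We study the lattices
$$
L_w=U_w\cap\mathbb Z^V .
$$
Since the $\Psi_s$ are rational, $L_w$ spans $U_w$.

The group $G=\operatorname{Aut}H(n,q)$ preserves $L_w$, and it acts irreducibly on $U_w$. To see the latter, note that $G$ is transitive on ordered pairs of words at each given distance. The matrices commuting with $G$ therefore form a space of dimension $n+1$, which must be spanned by the orthogonal projections onto $U_0,\dots,U_n$. The orthogonal projection onto any $G$-invariant subspace commutes with $G$, so that subspace is a sum of some of the $U_w$.

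Consequently, Proposition 6 applies to every $L_w$. It remains to compute $\delta(L_w)$.

### 3.2. Brackets

We use the bracket description of the symmetric chain decomposition, due to Greene and Kleitman [5]. In a word $s\in V$, read each $0$ as an opening bracket and each $1$ as a closing bracket, and ignore all other letters. Match the brackets in the usual way. This produces disjoint *matched pairs* of positions $(i,j)$ with $i<j$, $s_i=0$ and $s_j=1$.

The unmatched brackets, read from left to right, form a word $1^{\alpha(s)}0^{\beta(s)}$. Put
$$
\nu(s)=\alpha(s)+\beta(s).
$$
If $n_0(s)$ and $n_1(s)$ denote the numbers of zeros and ones in $s$, then
$$
n_0(s)-n_1(s)=\beta(s)-\alpha(s). \tag{3}
$$

Replacing the unmatched brackets by $1^j0^{\nu(s)-j}$, for any $0\le j\le\nu(s)$, does not change the matched pairs. This partitions $V$ into *chains*. The chain of $s$ consists of $\nu(s)+1$ words of consecutive weights. Its lowest word, denoted by $s^\flat$, is obtained by turning the unmatched ones into zeros. In particular, the map $s\mapsto s^\flat$ is injective on the words of a given weight.

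Write $y_i=\varphi_1(x_i)$ and define
$$
P_s=\prod_{(i,j)\text{ matched}}(y_j-y_i)\;\prod_{\substack{i\text{ unmatched}\\ s_i=1}}\Big(y_i-\frac1q\Big)\;\prod_{i:\,s_i\ge2}\varphi_{s_i}(x_i). \tag{4}
$$
Products of differences of this type are classical in the theory of trades. The triangularity argument below is in the spirit of the diagonal forms of inclusion matrices [15].

**Theorem 7.** *The functions $q^{\alpha(s)}P_s$ with $|s|=w$ form a $\mathbb Z$-basis of $L_w$. Moreover,*
$$
\delta(L_w)=q^{\bar\nu_w},
$$
*where $\bar\nu_w$ is the average of $\nu(s)$ over the words of weight $w$.*

*Proof.* Let $\Gamma_w$ be the lattice with basis $\{\Psi_s:|s|=w\}$. For a word $s$, put $\sigma(s)=\sum_{i:\,s_i=1}i$.

*Step 1: $L_w\subseteq\Gamma_w$.* The difference $\Psi_s-\Phi_s$ is a linear combination of functions $\Phi_r$ with $|r|<|s|$. So if $f=\sum_{|s|=w}c_s\Psi_s$, then $c_s$ is also the coefficient of $\Phi_s$ in $f$. When $f$ is integer-valued, this coefficient is an integer.

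*Step 2: the determinant of $\Gamma_w$.* Let $K$ be the Gram matrix of $\psi_1,\dots,\psi_{q-1}$. The system $\psi_0,\dots,\psi_{q-1}$ is obtained from a basis of $\mathbb Z^q$ by a unitriangular change, so its Gram determinant is $1$. The function $\psi_0$ has squared norm $q$ and is orthogonal to the others. Hence $\det K=1/q$.

If the words $s$ and $s'$ have different supports, then $\Psi_s\perp\Psi_{s'}$. The functions $\Psi_s$ whose words have a given support of size $w$ have Gram matrix $q^{n-w}K^{\otimes w}$. This matrix has order $(q-1)^w$ and determinant
$$
q^{(n-w)(q-1)^w-w(q-1)^{w-1}}.
$$
Writing $\mathbb E$ for the average over the words of weight $w$ and using (3), we obtain
$$
\log_q\delta(\Gamma_w)=n-w-\frac{w}{q-1}=\mathbb E(n_0-n_1)=\mathbb E(\beta-\alpha). \tag{5}
$$

*Step 3: the $P_s$ with $|s|=w$ form a basis of $\Gamma_w$.* In (4), write $y_j-y_i=\psi_1(x_j)-\psi_1(x_i)$ and expand the first product. One term is $\Psi_s$. Every other term is $\pm\Psi_r$, where $r$ is obtained from $s$ by moving some ones to the left. Thus $|r|=w$ and $\sigma(r)<\sigma(s)$. The transition matrix is therefore integral and unitriangular.

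*Step 4: for integers $c_s$, the function $f=\sum_{|s|=w}c_sP_s$ is integer-valued if and only if $q^{\alpha(s)}\mid c_s$ for all $s$.* Each $q^{\alpha(s)}P_s$ is integer-valued, which proves sufficiency.

For necessity, expand (4) in the basis $\{\Phi_r\}$. The terms of lowest weight arise by choosing $-1/q$ in every factor of the second product. Hence
$$
P_s=\Big(-\frac1q\Big)^{\alpha(s)}\Phi_{s^\flat}+\sum_r a_{s,r}\Phi_r, \tag{6}
$$
where every $r$ in the sum satisfies

- $|r|>|s^\flat|$, or
- $|r|=|s^\flat|$ and $\sigma(r)<\sigma(s^\flat)$.

Suppose that $f$ is integer-valued. Subtract from $f$ all terms $c_sP_s$ with $q^{\alpha(s)}\mid c_s$. The result $f'$ is still integer-valued. If any terms remain, choose among them an $s$ with $|s^\flat|$ minimal and, subject to this, with $\sigma(s^\flat)$ maximal.

By (6) and the injectivity of $s\mapsto s^\flat$, the function $\Phi_{s^\flat}$ occurs in no other remaining $P_{s'}$. Its coefficient in $f'$ is therefore $c_s(-1/q)^{\alpha(s)}$. This is not an integer, a contradiction.

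Steps 1, 3 and 4 prove the assertion about the basis. They also give $[\Gamma_w:L_w]=\prod_{|s|=w}q^{\alpha(s)}$. Together with (5), this yields
$$
\log_q\delta(L_w)=\mathbb E(\beta-\alpha)+2\,\mathbb E\alpha=\bar\nu_w. \qquad ∎
$$

For example, let $q=2$, $n=4$ and $w=2$. The words $0011$, $0101$, $0110$, $1001$, $1010$, $1100$ have $\nu=0,0,2,2,2,4$. So the integer kernel of the adjacency matrix of the $4$-cube has squared determinant $2^{10}$.

## 4. The average number of unmatched brackets

We use Wallis's inequalities
$$
\frac1{\sqrt{\pi(k+1/2)}}\le\frac1{4^k}\binom{2k}{k}=\frac{1}{2^{2k-1}}\binom{2k-1}{k}\le\frac1{\sqrt{\pi k}}\qquad(k\ge1). \tag{7}
$$

**Lemma 8.** *Let $0\le w\le n$.*

*(a) If $q=2$, then*
$$
\bar\nu_w\ge \frac{2^n}{\binom n{\lfloor n/2\rfloor}}-1\ge\sqrt{\pi n/2}-1.
$$
*The first inequality is an equality for $w=\lceil n/2\rceil$.*

*(b) For every $q\ge 2$, we have $\bar\nu_w\ge\sqrt{\pi n/q}-4$.*

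*(c) For every $q\ge 2$, we have $\bar\nu_n=n/(q-1)$.*

*Proof.* (a) A chain with $t$ matched pairs has one word of each weight $t,t+1,\dots,n-t$. Every chain thus meets weight $\lceil n/2\rceil$. So there are $\binom n{\lfloor n/2\rfloor}$ chains, and their average size is $2^n/\binom n{\lfloor n/2\rfloor}$.

The number $\bar\nu_w+1$ is the average size of the chains that meet weight $w$. These are exactly the chains of size at least $|n-2w|+1$. Their average size is at least the average over all chains. This proves the first inequality and the equality case. The second inequality follows from (7).

(b) Let $s$ be a uniformly random word of weight $w$, and put $X=n_0(s)+n_1(s)$. Condition on the positions and values of the letters greater than $1$. The remaining letters then form a uniformly random binary word of length $X$ and of a fixed weight. Part (a), whose final bound is trivial for the empty word, gives
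$$
\bar\nu_w\ge\sqrt{\pi/2}\;\mathbb E\sqrt X-1 .
$$

The variable $X$ is $n-w$ plus a binomial variable with parameters $w$ and $1/(q-1)$. Its variance is therefore at most its mean $\mu>0$, and
$$
\mathbb E\,\big|\sqrt X-\sqrt\mu\big|\le\frac{\mathbb E|X-\mu|}{\sqrt\mu}\le1.
$$
Hence
$$
\bar\nu_w\ge\sqrt{\pi\mu/2}-\sqrt{\pi/2}-1. \tag{8}
$$

Put $\rho=\sqrt{\pi n/q}$ and $\theta=\mathbb E(n_0-n_1)=n-qw/(q-1)$. By (3), $\bar\nu_w\ge|\theta|$. We may thus assume that $\rho>4$ and $|\theta|<\rho$. Since
$$
\mu=n-w+\frac w{q-1}=\frac{2n}q+\Big(1-\frac2q\Big)\theta\ge\frac{2n}q-\rho,
$$
we have $\pi\mu/2\ge\rho(\rho-\pi/2)\ge(\rho-\pi/2)^2$. Now (8) gives
$$
\bar\nu_w\ge\rho-\pi/2-\sqrt{\pi/2}-1>\rho-4.
$$

(c) A word of weight $n$ has no zeros, so $\nu(s)=n_1(s)$. The average of $n_1(s)$ over these words is $n/(q-1)$. ∎

## 5. Counting codes, colorings and quasigroups

**Proof of Theorem 2.** If $\lambda$ is not an eigenvalue of $A$, the equation has at most one solution. If $\lambda=\lambda_w$, the set of integer solutions is empty or is a coset of $L_w$. By Proposition 6 and Theorem 7, it contains at most
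$$
\tfrac32\exp\!\big(\tau(q^n)\,R\,q^{-\bar\nu_w}\big) \tag{9}
$$
functions with $\|f\|^2\le R$. Apply Lemma 8(b), or Lemma 8(a) when $q=2$. ∎

**Proof of Theorem 1.** The indicator $f$ of a perfect binary code satisfies $Af+f=\mathbf 1$ and $\|f\|^2=2^n/(n+1)$. Since $2<3\ln2$,
$$
\frac{\tau(2^n)}{\ln2}\le100\pi\ln2\cdot(n+3)^2\le217.8\,(n+3)^2. \tag{10}
$$
Theorem 2 with $q=2$ gives
$$
\log B(n)\le\log\tfrac32+435.6\,\frac{(n+3)^2}{n+1}\,2^{\,n-\sqrt{\pi n/2}}.
$$
For $n\ge3$ we have $(n+3)^2/(n+1)\le n+6$. Replacing $435.6$ by $436$ absorbs the term $\log\frac32$. ∎

**Proof of Corollary 3.** For fixed $q$ we have $\tau(q^n)=O(n^2)$.

(a) Apply Theorem 2 with $\lambda=-1$, $g=\mathbf 1$ and $R=q^n/(1+n(q-1))$.

(b) The indicator $f$ of a cell lies in a $k$-dimensional $A$-invariant space. Hence $f=\sum_{w\in J}f_w$ with $f_w\in U_w$, for some $J\subseteq\{0,\dots,n\}$ with $|J|\le k$. For $w\in J$, put
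$$
h_w=\prod_{j\in J\setminus\{w\}}(A-\lambda_jI)\,f=\prod_{j\in J\setminus\{w\}}(\lambda_w-\lambda_j)\,f_w .
$$
The first expression shows that $h_w$ is integer-valued. The second shows that $h_w\in U_w$, that $\|h_w\|^2\le(qn)^{2k-2}q^n$, and that $J$ and the functions $h_w$ determine $f$.

There are at most $2^{n+1}$ choices of $J$. By Theorem 2, the logarithm of the number of choices of each $h_w$ is $O\big(n^{2k}q^{\,n-\sqrt{\pi n/q}}\big)$. A coloring is determined by $k$ sets $J$ and at most $k^2$ functions $h_w$, which proves (b).

(c) The graph of an $n$-ary quasigroup is a set of $q^n$ vertices of $H(n+1,q)$ that meets every axis-parallel line exactly once. The difference of the indicators of two such sets has sum zero on every line, so it belongs to the lattice $L_{n+1}$ of $H(n+1,q)$. All these indicators thus lie in one coset of that lattice. Apply (9) in dimension $n+1$, with $R=q^n$ and with $\bar\nu_{n+1}=(n+1)/(q-1)$ from Lemma 8(c). ∎

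## 6. Counting bent and plateaued functions

**Proof of Theorem 4.** Let $N=2^n$ and $k=\lceil n/2\rceil$. Let $H=\big((-1)^{u\cdot x}\big)_{u,x\in\mathbb F_2^n}$ be the Sylvester matrix, and put
$$
\Lambda=\{f\in\mathbb Z^N: Hf\in2^k\mathbb Z^N\}.
$$
This lattice has rank $N$. For every function $b$ counted in the theorem, $(-1)^b$ is a vector of $\Lambda$ of squared norm $N$.

*Symmetry.* Let $G$ be generated by the translations $f(x)\mapsto f(x+a)$ and the modulations $f(x)\mapsto(-1)^{a\cdot x}f(x)$. These maps are orthogonal. The transform $H$ interchanges translations and modulations, so $G$ preserves $\Lambda$.

A matrix commuting with all modulations is diagonal, and a diagonal matrix commuting with all translations is scalar. Applying this to the orthogonal projection onto an invariant subspace shows that $G$ acts irreducibly on $\mathbb R^N$.

*Determinant.* The matrix $H$ is the $n$-th tensor power of
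$$
\begin{pmatrix}1&1\\1&-1\end{pmatrix}
=\begin{pmatrix}1&0\\1&-1\end{pmatrix}
\begin{pmatrix}1&0\\0&2\end{pmatrix}
\begin{pmatrix}1&1\\0&1\end{pmatrix}.
$$
Thus $H=SDT$, where $S,T\in GL_N(\mathbb Z)$ and $D$ is diagonal with entries $2^{|x|}$. A vector $f\in\mathbb Z^N$ lies in $\Lambda$ exactly when $2^{k-|x|}$ divides $(Tf)(x)$ for every $x$ with $|x|<k$. Therefore
$$
\log\det\Lambda=\sum_{j<k}(k-j)\binom nj\ge\frac12\sum_{j<k}(n-2j)\binom nj=\frac k2\binom nk .
$$
The last sum telescopes, because $(n-2j)\binom nj=(j+1)\binom n{j+1}-j\binom nj$. Since $n\in\{2k-1,2k\}$, inequality (7) gives
$$
\log\delta(\Lambda)\ge\frac{k}{2^n}\binom nk\ge\frac k{\sqrt{\pi(k+1/2)}}\ge\sqrt{\frac{k-1/2}\pi}\ge\sqrt{\frac{n-1}{2\pi}} .
$$

*Counting.* By Proposition 6 with $R=2^n$ and by (10), the logarithm of the number of functions is at most
$$
\log\tfrac32+217.8\,(n+3)^2\,2^{\,n-\sqrt{(n-1)/(2\pi)}} .
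$$
Replacing $217.8$ by $218$ absorbs the first term. ∎

## 7. The limit of the method

The proof of Theorem 1 uses only the linear equation, integrality and the Euclidean norm. For the corresponding lattice-point problem, the saving in the exponent is exactly of order $\sqrt n$.

**Proposition 9.** *For odd $n$, let $Z(n)$ be the number of functions $f:\{0,1\}^n\to\mathbb Z$ with $Af=-f$ and $\|f\|^2\le2^n/(n+1)$. As $n\to\infty$,*
$$
n-2\sqrt{\pi n/2}-O(\log n)\le\log\log Z(n)\le n-\sqrt{\pi n/2}+O(\log n).
$$

*Proof.* The upper bound follows from Theorem 2. For the lower bound, let $n$ be large and put
$$
r=\big\lceil\sqrt{\pi n/2}+\log(4n+4)\big\rceil,\qquad \ell=n-2r.
$$
Let $L$ be the lattice of integer eigenfunctions of $H(\ell,2)$ with eigenvalue $-1$. Its rank $d=\binom \ell{(\ell+1)/2}$ satisfies $2^\ell/(\ell+1)\le d\le2^\ell$. Theorem 7, the equality case of Lemma 8(a), and (7) give
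$$
\log\delta(L)\le\sqrt{\pi(\ell+2)/2}\le\sqrt{\pi n/2}.
$$

By the Blichfeldt–van der Corput theorem (see [10, Theorem 1.1]), a ball $\Omega$ in $\operatorname{span}L$ centered at the origin contains at least $2^{-d}\operatorname{vol}(\Omega)/\det L$ points of $L$. The ball of squared radius $4d\,\delta(L)$ contains a cube of side $4\sqrt{\delta(L)}$, whose volume is $4^d\det L$. Hence at least $2^d$ functions $h\in L$ satisfy
$$
\|h\|^2\le2^{\,\ell+2+\sqrt{\pi n/2}}.
$$

For each such $h$, put
$$
f(x)=h(x_1,\dots,x_\ell)\prod_{j=1}^r(x_{\ell+2j}-x_{\ell+2j-1}).
$$
Each factor in the product is an eigenfunction of $H(2,2)$ with eigenvalue $0$ and squared norm $2$. Therefore $Af=-f$ and
$$
\|f\|^2=2^r\|h\|^2\le2^{\,n-r+2+\sqrt{\pi n/2}}\le\frac{2^n}{n+1}.
$$
Distinct $h$ give distinct $f$. Thus $\log\log Z(n)\ge\log d\ge n-2r-\log(n+1)$. ∎

The difference of the indicators of two perfect codes is an integer eigenfunction of squared norm at most $2^{n+1}/(n+1)$. By Proposition 9, counting all such eigenfunctions cannot give $\log\log B(n)\le(1-\varepsilon)n$. A proof of that bound would need further information, such as the fact that these differences take only the values $0$ and $\pm1$.
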